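\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amssymb,fullpage}

\newcommand\RR{\mathbf{R}}
\newcommand\QQ{\mathbf{Q}}
\newcommand\ZZ{\mathbf{Z}}
\newcommand\AAA{\mathbf{A}}
\newcommand\fo{\mathfrak{o}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fc{\mathfrak{c}}
\newcommand\fd{\mathfrak{d}}
\newcommand\ff{\mathfrak{f}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fq{\mathfrak{q}}
\newcommand\fs{\mathfrak{s}}
\newcommand\Nm{\mathcal{N}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cP{\mathcal{P}}
\newcommand\cQ{\mathcal{Q}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
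\newtheorem{theo}{Theorem}

\begin{document}

\title{Kronecker points and the pair correlation of $\alpha n^2$ over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a number field with ring of integers $\fo$, and let $\alpha\in K\otimes\RR$ have Diophantine type less than $3$. We prove that the points $\alpha n^2$, with $n\in\fo$ of size $N$, have Poissonian pair correlation on the torus $(K\otimes\RR)/\fo$, with error term $O((\log N)^{-1/34})$. The exponent $3$ is sharp. We also obtain cancellation in sums of $\mathrm{GL}_2$ Hecke eigenvalues over Bohr sets of square-root density, without the Ramanujan--Petersson conjecture. Both results follow from the equidistribution of sparse Kronecker points on expanding horospheres.
\end{abstract}

\section{Introduction}

The pair correlation of a finite set in a torus counts the pairs of points whose distance is comparable to the mean spacing. It is called Poissonian if, in the limit, it agrees with that of independent uniform points. The basic arithmetic example is $\alpha n^2$ modulo one. Rudnick and Sarnak \cite{RS} showed that its pair correlation is Poissonian for almost all real $\alpha$, and they predicted the same for every $\alpha$ that is not too well approximable. Marklof and Str\"ombergsson \cite{MS} reduced this to the equidistribution of the $N$ points $m\alpha+i/N^2$, $1\le m\le N$, on a modular surface. See also \cite{RSZ} and \cite{HB}. The height $N^{-2}$ is critical: here a termwise estimate of the Fourier expansion gives no decay, even under the Ramanujan--Petersson conjecture.

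Very recently, Hille \cite{Hille} proved the conjecture for all real $\alpha$ of irrationality exponent less than $3$. His theorem is a limit statement on the circle $\RR/\ZZ$.

Here we solve the problem over an arbitrary number field, and we give a rate. Let $K$ have degree $d$ and ring of integers $\fo$, and put $K_\infty=K\otimes\RR$. For $x\in K_\infty$, let $|x|$ be the largest absolute value of its components, and let $\|x\|=\min_{k\in\fo}|x+k|$. The Haar measure on $K_\infty$ gives volume $1$ to the $d$-dimensional torus $K_\infty/\fo$. We assume that $\alpha\in K_\infty$ satisfies, for some $2\le\kappa<3$,
\begin{equation}\label{dioph}
\|\alpha r\|\gg |r|^{1-\kappa},\qquad 0\ne r\in\fo.
\end{equation}

\begin{theo}\label{pairtheorem}
Assume \eqref{dioph}. Let $w$ and $f$ be compactly supported Lipschitz functions on $K_\infty^2$ and $K_\infty$, respectively. Then for $N\ge 2$,
\begin{equation}\label{pairformula}
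\frac1{N^d}\sum_{\substack{n_1,n_2,k\in\fo\\ n_1\ne\pm n_2}} w\Bigl(\frac{n_1}N,\frac{n_2}N\Bigr) f\bigl(N(\alpha n_1^2-\alpha n_2^2+k)\bigr)=\int w\int f+O_{K,\alpha,w,f}\bigl((\log N)^{-1/34}\bigr).
\end{equation}
\end{theo}

To recover the usual formulation, let $\Omega,D\subset K_\infty$ be bounded sets with boundaries of measure zero, such that $\vol\Omega>0$ and $\Omega\cap(-\Omega)=\emptyset$. Put $J=\#(\fo\cap N\Omega)$. Approximating indicator functions from above and below, we get
\[
\frac1J\#\bigl\{n_1\ne n_2\in\fo\cap N\Omega:\ \alpha n_1^2-\alpha n_2^2\in J^{-1/d}D+\fo\bigr\}\longrightarrow\vol D .
\]
This is the multidimensional Poissonian property studied in \cite{HKLSU} and \cite{Marklof}. To our knowledge, for $K\ne\QQ$ it was not known for any explicit $\alpha$. Condition \eqref{dioph} holds whenever every component of $\alpha$ is algebraic and lies outside the corresponding image of $K$. For instance, the points $\sqrt2(x+iy)^2$ modulo $\ZZ[i]$ have Poissonian pair correlation. For $\kappa=3$ the theorem fails over every $K$. Both assertions are checked in Section \ref{sec:dioph}.

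The same equidistribution statement controls Hecke eigenvalues on the Bohr set $|r|\ll N^2$, $\|\alpha r\|\ll 1/N$. This set contains about $N^d$ of the $N^{2d}$ integers of that size.

\begin{theo}\label{hecketheorem}
Assume \eqref{dioph}. Let $\pi$ be a unitary cuspidal automorphic representation of $\mathrm{GL}_2(\AAA_K)$, with Hecke eigenvalues $\lambda_\pi$. Let $W\in C_c^\infty(K_\infty^\times)$, and let $f$ be a Schwartz function on $K_\infty$. Then for $N\ge2$ and $\varepsilon>0$,
\[
\sum_{0\ne r\in\fo}\ \sum_{k\in\fo}\lambda_\pi(r\fo)\,W\Bigl(\frac r{N^2}\Bigr)f\bigl(N(\alpha r+k)\bigr)\ll_{K,\alpha,\pi,W,f,\varepsilon} N^d(\log N)^{-1/6+\varepsilon}.
\]
\end{theo}

For comparison, under the Ramanujan--Petersson and Sato--Tate conjectures, a sieve bound for the absolute values would save the smaller exponent $1-8/(3\pi)=0.151\ldots$.

In both theorems we write the sum as the average of an automorphic function over Kronecker points on a horosphere. This function is a Siegel transform in Theorem \ref{pairtheorem}. In Theorem \ref{hecketheorem} it is a cusp form with prescribed Kirillov vector, a device used for shifted convolution sums by Blomer and Harcos \cite{BH} and, over general number fields, by Maga \cite{Maga}. The average is evaluated in Theorem \ref{equitheorem} of Section \ref{sec:equi}.

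The architecture of the proof is due to Hille \cite{Hille}. One extracts a large and a small prime from the index $m$. The small primes act independently on a common congruence cover, and a determinant argument, akin to Gallagher's larger sieve \cite{Gallagher}, controls the large prime. The cusp is treated with Hooley's $\Delta$-function. We add two ingredients. First, we thicken the points and compare them directly on the cover. This replaces reduced bases, and it is insensitive to units and to the class group. Second, we use Ramar\'e's weights and Bernstein's inequality to obtain an error term that decreases with the mean of the test function. This reaches so far into the cusp that Hooley's original Fourier bound \cite{Hooley}, which carries over to ideals, suffices for the rest.

\subsection{The number field}

Throughout, $N$ is large, $\varepsilon>0$ is small, and
\[
L=\log N,\qquad E=L^{-1/3+\varepsilon},\qquad \sigma=3/\kappa-1\in(0,1/2].
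\]
Implied constants may depend on $K$, $\alpha$, $\varepsilon$ and all other fixed data. We write $\Nm$ for the norm of an ideal, $\tau$ for the number of its divisors, and $\fd$ for the different. A function of ideals is evaluated at $r\in\fo$ through $r\fo$. The component of $x\in K_\infty$ at an archimedean place $v$ is $x_v$, and $\psi(x)=e^{2\pi i\,\mathrm{Tr}(x)}$.

We need two consequences of the unit theorem. Every principal fractional ideal $\fb$ has a generator $b$ with $|b_v|\asymp\Nm(\fb)^{1/d}$ for all $v$. If each $|b_v|$ is confined to an interval whose endpoints have ratio at most $Z\ge2$, then $\fb$ has $O((\log Z)^d)$ generators $b$ in that range.

\subsection{Matrix groups and lattices}

The group $G=\mathrm{SL}_2(K_\infty)$ acts on column vectors in $K_\infty^2$. We extend $|\cdot|$ to vectors and matrices by taking the maximum over the entries. Put
\[
a(y)=\begin{pmatrix}y^{-1}&0\\0&y\end{pmatrix},\qquad n(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad e_2=\begin{pmatrix}0\\1\end{pmatrix}.
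\]
A \emph{lattice} is a discrete cocompact $\fo$-submodule $\Lambda\subset K_\infty^2$. For $i=1,2$, let $\ell_i(\Lambda)$ be the least $t$ such that the ball $|x|\le t$ contains $i$ vectors of $\Lambda$ that are independent over $K$. Multiplying such vectors by an integral basis, we see that $d$ of the successive minima of $\Lambda$ are $\asymp\ell_1$ and the other $d$ are $\asymp\ell_2$. Minkowski's second theorem and the standard lattice point bound give
\begin{equation}\label{minkowski}
(\ell_1\ell_2)^d\asymp\vol(K_\infty^2/\Lambda),\qquad
\#\{0\ne x\in\Lambda:|x|\le t\}\ll\Bigl(\frac t{\ell_1}\Bigr)^d+\Bigl(\frac{t^2}{\ell_1\ell_2}\Bigr)^d .
\end{equation}

Fix a fractional ideal $\ff$ and a nonzero ideal $\fc\subseteq\fo$. A \emph{marked lattice} is a lattice $\Lambda$ together with an element of $\Lambda/\fc\Lambda$. Let $X$ be the $G$-orbit of $(\ff\oplus\fo,e_2)$. Thus $X=G/\Gamma$, where
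\[
\Gamma=\left\{\begin{pmatrix}a&b\\c&e\end{pmatrix}\in\mathrm{SL}_2(K):\ a\in\fo,\ b\in\ff\fc,\ c\in\ff^{-1},\ e\in1+\fc\right\}.
\]
The \emph{Kronecker points} are
\[
x_m=a(N)n(\alpha m)\Gamma\in X,\qquad m\in\ff^{-1}.
\]
The lattice of $x_m$ consists of the vectors $(n/N,\,N(\alpha mn+k))$ with $n\in\ff$ and $k\in\fo$. On $X$ we put $\hgt=\max(1,\ell_1^{-d})$. By \eqref{minkowski}, a lattice $x\in X$ has $O(\hgt(x))$ points in any fixed ball.

\subsection{Measures}

We fix a Haar measure on $G$, and $\vol$ refers to it both on $G$ and on its quotients. Integrals, inner products and probabilities on a $G$-orbit of finite volume are taken with respect to the invariant \emph{probability} measure. The symbol $\avg$ denotes a uniform average over a finite set.

\section{Background on automorphic functions}

\subsection{The mean value formula}

Let $\ff=\fo$ and $\fc=2\fo$. For $(\Lambda,v)\in X$ and $x\in\Lambda$, the determinant $\det(x,v)$ is a well-defined element of $\fo/2\fo$. Siegel's formula in its adelic form \cite{Weil} says that the mean of $\sum_{0\ne x\in K^2}h(gx)$ over $\mathrm{SL}_2(\AAA_K)/\mathrm{SL}_2(K)$ is the integral of $h$ over $\AAA_K^2$. In particular, for $h\in C_c(K_\infty^2)$ and $j\in\fo$,
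\begin{equation}\label{siegel}
\int_X\ \sum_{\substack{0\ne x\in\Lambda\\ \det(x,v)\equiv j\ (2)}}h(x)=2^{-d}\int_{K_\infty^2}h .
\end{equation}
Applying this to small balls and summing over $j$, we see that the set $\{\hgt>H\}\subset X$ has measure $O(H^{-2})$ for $H\ge1$.

\subsection{Hecke correspondences}\label{sec:hecke}

Let $\fp\nmid\fc$ be a prime. A \emph{$\fp$-neighbour} of $\Lambda$ is a sublattice $\Lambda'$ with $\Lambda/\Lambda'\cong\fo/\fp$. There are $\Nm\fp+1$ of them. Each inherits a marking from $\Lambda$, because $\Lambda'/\fc\Lambda'\cong\Lambda/\fc\Lambda$.

Let $\cB$ be a finite, possibly empty, set of primes not dividing $\fp\fc$. Let $Y$ be the $G$-orbit of a tuple $y=(\Lambda,(\Lambda_\fq)_{\fq\in\cB})$, where $\Lambda$ is a marked lattice and $\Lambda_\fq$ is a $\fq$-neighbour. By strong approximation, the stabilizer of the marked lattice acts transitively on the simultaneous choices of neighbours at $\fp$ and at all $\fq\in\cB$. This has two consequences.

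First, for a random point of $Y$, the $\Lambda_\fq$ are independent and uniform conditionally on $\Lambda$. Second, the tuples
\[
y(\Lambda')=\bigl(\Lambda',(\Lambda'\cap\Lambda_\fq)_{\fq\in\cB}\bigr),
\]
where $y\in Y$ and $\Lambda'$ is a $\fp$-neighbour of $\Lambda$, form a single $G$-orbit $Y_\fp$. Define $T_\fp:L^2(Y_\fp)\to L^2(Y)$ by $T_\fp F(y)=\avg_{\Lambda'}F(y(\Lambda'))$.

\begin{lemm}\label{heckelemma}
Uniformly in $Y$, we have $\|T_\fp F-\int F\|_2\ll(\Nm\fp)^{-1/4}\|F\|_2$.
\end{lemm}
\begin{proof}
The adjoint of $T_\fp$ averages over the overlattices, so $T_\fp$ preserves constants and means. Moreover
\[
T_\fp T_\fp^*=\frac{\mathrm{Id}+\Nm\fp\cdot T'}{\Nm\fp+1},
\]
where $T'$ is the averaging Hecke operator on the congruence quotient $Y$ attached to $\diag(\varpi,\varpi^{-1})\in\mathrm{SL}_2(K_\fp)$, with $\varpi$ a uniformizer. The exponent $1/4$ towards the Ramanujan--Petersson conjecture \cite{GJ} shows that $T'$ has norm $O((\Nm\fp)^{-1/2})$ on functions of mean zero, uniformly in the level. Compare \cite{COU}.
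\end{proof}

\subsection{The Kirillov model}

\begin{lemm}\label{kirillovlemma}
Let $\pi$ and $W$ be as in Theorem \ref{hecketheorem}. Let $\ff=\fd$, and let $\fc$ be the conductor of $\pi$. There is a bounded function $\Phi$ on $X$ such that $\int\Phi=0$, $\Phi(ux)-\Phi(x)\ll|u-1|$ for $u\in G$, and
\[
\Phi(a(y)n(x)\Gamma)=\omega(y)\,y^{-d}\sum_{0\ne r\in\fo}\lambda_\pi(r)W(r/y^2)\psi(rx),\qquad y>0,\ x\in K_\infty,
\]
where $|\omega(y)|=1$.
\end{lemm}
\begin{proof}
We use \cite[Propositions 2.1 and 4.8, and the proof of Theorem 2]{Maga}. For every $W_0\in C_c^\infty(K_\infty^\times)$, these provide a smooth vector $\phi\in\pi$, new at all finite places, such that $\phi$ and its right derivatives are bounded and
\[
\phi\begin{pmatrix}y&x\\0&1\end{pmatrix}=\sum_{0\ne r\in\fo}\frac{\lambda_\pi(r)}{\sqrt{\Nm(r\fo)}}W_0(ry)\psi(rx),\qquad y\in K_\infty^\times,\ x\in K_\infty.
\]
In the normalization used there, $\phi$ is left invariant under the transpose of $\Gamma$. Take for $W_0$ the product of $W$ with the square root of the absolute norm, and put $\Phi(g\Gamma)=\phi(g^T)$. The factor $\omega$ is the central character. The mean of $\Phi$ vanishes by cuspidality.
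\end{proof}

\section{Divisor sums over Bohr sets}

In this section we bound the number of Kronecker points high in the cusp. For $0<t\ll1$, put
\[
\cA(t)=\{0\ne r\in\fo:\ |r|\le tN^2,\ \|\alpha r\|\le t/N\},\qquad V=V(t)=\vol\{x\in K_\infty^2:|x|\le t\}\,N^d .
\]
Thus $V\asymp(t^2N)^d$.

\subsection{Multiplicative functions}

\begin{lemm}\label{bohrlemma}
We have $\#\cA(t)\ll(t^2N)^d+(tN^{1-\sigma})^d$. If $t\ge N^{-\sigma/2}$ and $\Nm\fb\le N^{\sigma/4}$, then
\begin{equation}\label{level}
\#(\cA(t)\cap\fb)=V/\Nm\fb+O(VN^{-\sigma/2}).
\end{equation}
For such $t$ and $0<\beta\le1$, at most $O(V\beta+VN^{-\sigma/2})$ elements of $\cA(t)$ have $\min_v|r_v|\le\beta tN^2$.
\end{lemm}
\begin{proof}
The set $\cA(t)$ corresponds bijectively to the nonzero vectors of size at most $t$ in the lattice
\[
\Lambda=\{(r/N^2,\,N(\alpha r+k)):r,k\in\fo\},
\]
whose covolume is $N^{-d}$. A shortest vector has $r\ne0$, so \eqref{dioph} gives $\ell_1/N\gg(\ell_1N^2)^{1-\kappa}$. This means $\ell_1\gg N^{\sigma-1}$. Now \eqref{minkowski} gives the first claim, and also $\ell_2\ll N^{-\sigma}$.

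The condition $r\in\fb$ defines a sublattice of index $\Nm\fb$. It contains $\Nm\fb\cdot\Lambda$, so it has a fundamental domain of diameter $O(\Nm\fb\cdot N^{-\sigma})$. Comparing lattice points with volume proves \eqref{level}. The same comparison for $\Lambda$ proves the last claim.
\end{proof}

The next lemma is a version of the theorem of Erd\H os and Shiu \cite{Shiu}. Its first step is Landreau's argument \cite{Landreau}.

\begin{lemm}\label{shiulemma}
Let $t\ge N^{-\sigma/2}$. Then $\sum_{r\in\cA(t)}\tau(r)^2\ll VL^{O(1)}$. Uniformly for multiplicative functions $g$ on ideals with $0\le g\le\tau$,
\[
\sum_{r\in\cA(t)}g(r)\ll VL^\varepsilon\exp\Bigl(\sum_{\Nm\fp\le N}\frac{g(\fp)-1}{\Nm\fp}\Bigr).
\]
\end{lemm}
\begin{proof}
Put $z=N^{\sigma/20}$. Grouping prime factors greedily, we write $r\fo$ as a product of $O(1)$ ideals, each either prime or of norm at most $z$. Hence
\[
\tau(r)^2\ll\sum_{\fb\mid r,\ \Nm\fb\le z}\tau(\fb)^{O(1)},
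\]
and \eqref{level} gives the first bound.

Put $s=\log L/\sqrt{\log\log L}$ and $y=N^{1/s}$. Call an ideal smooth if all its prime factors have norm at most $y$, and let $\fb$ be the largest smooth divisor of $r\fo$. The cofactor has $O(s)$ prime factors, so $g(r)\ll L^{\varepsilon/2}g(\fb)$.

Suppose first that $\Nm\fb\le z$. By \eqref{level} and Selberg's upper bound sieve of level $z^2$, each such $\fb$ arises from $O(V/(\Nm\fb\log y))$ elements $r$. Their total contribution is therefore
\[
\ll VL^{\varepsilon/2}\exp\Bigl(\sum_{\Nm\fp\le y}\frac{g(\fp)-1}{\Nm\fp}\Bigr).
\]
Extending the sum to $\Nm\fp\le N$ costs a factor $s^{O(1)}$.

If $\Nm\fb>z$, then $r$ has a smooth divisor with norm in $(z,zy]$. Apply \eqref{level} and Rankin's trick with $\beta=\log s/(2\log y)$. The number of these $r$ is
\[
\ll Vz^{-\beta}\prod_{\Nm\fp\le y}\bigl(1-\Nm\fp^{\beta-1}\bigr)^{-1}\ll VL\exp\Bigl(-\frac{\sigma}{40}s\log s+O(\sqrt s)\Bigr),
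\]
which is $O(VL^{-A})$ for every fixed $A$. By Cauchy--Schwarz and the first bound, they contribute $O(V/L)$. This is acceptable, because the exponential in the statement is $\gg1/L$.
\end{proof}

Hooley's function for ideals is $\Delta(r)=\max_{u\in\RR}\#\{\fb\mid r:e^u<\Nm\fb\le e^{u+1}\}$.

\begin{lemm}\label{deltalemma}
For $t\ge N^{-\sigma/2}$, we have $\sum_{r\in\cA(t)}\Delta(r)\ll VL^{4/\pi-1+\varepsilon}$.
\end{lemm}
\begin{proof}
We follow \cite{Hooley}. Majorizing a unit interval by a multiple of the Fej\'er kernel gives
\[
\Delta(r)\ll\int_0^1g_\theta(r)\,d\theta,\qquad g_\theta(r)=\Bigl|\sum_{\fb\mid r}\Nm\fb^{i\theta}\Bigr|.
\]
The function $g_\theta$ is multiplicative, and $g_\theta(\fp)=|1+\Nm\fp^{i\theta}|$. Let $1/L\le\theta\le1$. The primes with $\log\Nm\fp\le1/\theta$ contribute at most $\log(1/\theta)+O(1)$ to the exponent in Lemma \ref{shiulemma}. Since $|1+e^{ix}|$ has mean $4/\pi$, the prime ideal theorem shows that the other primes contribute $(4/\pi-1)\log(\theta L)+O(1)$. Thus
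\[
\sum_{r\in\cA(t)}g_\theta(r)\ll VL^{4/\pi-1+\varepsilon}\theta^{4/\pi-2}.
\]
For $\theta<1/L$ we use the bound $O(VL^{1+\varepsilon})$. Integration over $\theta$ finishes the proof.
\end{proof}

\subsection{A bound in the cusp}

\begin{prop}\label{cuspprop}
Let $\ff=\fo$, and fix $C\ge1$. For $H\ge1$,
\[
\sum_{\substack{0<|m|\le CN\\ \hgt(x_m)>H}}\hgt(x_m)\ll N^d\bigl(H^{-1}L^{4/\pi-1+\varepsilon}+N^{-\sigma/4}\bigr).
\]
\end{prop}
\begin{proof}
Consider the $m$ with $t/2<\ell_1(x_m)\le t$, where $t$ runs dyadically from $H^{-1/d}$ down to $1/N$. For each of them there is $0\ne n\in\fo$ with $|n|\le tN$ and $\|\alpha mn\|\le t/N$. Their contribution is therefore
\begin{equation}\label{dyadiccusp}
\ll t^{-d}\sum_{r\in\cA(Ct)}\varrho(r),\qquad \varrho(r)=\#\{(m,n)\in\fo^2:mn=r,\ |m|\le CN,\ |n|\le tN\}.
\end{equation}
Counting generators gives $\varrho(r)\ll L^d\tau(r)\ll N^\varepsilon$. If $t<N^{-\sigma/2}$, then by Lemma \ref{bohrlemma} the bound \eqref{dyadiccusp} is $O(N^{d+\varepsilon}(t^d+N^{-\sigma d}))$. These $t$ contribute $O(N^{d-\sigma/4})$ in total.

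Now let $t\ge N^{-\sigma/2}$, and let $A$ be a large constant. By Lemma \ref{bohrlemma}, the first bound of Lemma \ref{shiulemma} and Cauchy--Schwarz, the $r$ with $\min_v|r_v|\le L^{-A}tN^2$ contribute $O(V)$ to $\sum\varrho(r)$. For the remaining $r$, each admissible $m$ satisfies $L^{-A}N\le|m_v|\le CN$ at every place. So $\varrho(r)\ll(\log L)^{d+1}\Delta(r)$. By Lemma \ref{deltalemma}, the bound \eqref{dyadiccusp} is $O(t^dN^dL^{4/\pi-1+\varepsilon})$. It remains to sum over $t$.
\end{proof}

\section{The equidistribution of Kronecker points}\label{sec:equi}

The ideals $\ff$ and $\fc$ are again arbitrary.

\begin{theo}\label{equitheorem}
Assume \eqref{dioph}, and fix $C\ge1$. For $m\in\ff^{-1}$, let $F_m:X\to[0,1]$ be functions that vanish identically for $|m|>CN$ and satisfy
\begin{align}
|F_m(ux)-F_m(x)|&\le L^{10}|u-1|&&\text{for }u\in G,\label{lip1}\\
|F_m(x)-F_{m'}(x)|&\le L^{10}|m-m'|/N&&\text{for }m-m'\in\fc\ff^{-1}.\label{lip2}
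\end{align}
Put $I=N^{-d}\sum_m\int F_m$. Then
\[
N^{-d}\sum_{m\in\ff^{-1}}F_m(x_m)=I+O\bigl(\sqrt{IE}+E\bigr).
\]
\end{theo}

\subsection{The amplifier}

A \emph{block} is the set of prime ideals in a given ideal class with norm in a given interval $(2^i,2^{i+1}]$. Let $\cP$ and $\cQ$ be the unions of the blocks whose intervals lie in
\[
[\exp(L^{2/3}),\,N^{\sigma/2}]\qquad\text{and}\qquad[L^{100},\,\exp(L^{1/3})],
\]
respectively. Let $\omega_\cP(\fm)$ and $\omega_\cQ(\fm)$ count the distinct prime factors of $\fm$ in these sets. We use Ramar\'e's weights (see \cite[Section 17.3]{FI}):
\[
c(\fm)=\frac1{(1+\omega_\cP(\fm))(1+\omega_\cQ(\fm))},\qquad
\rho(m)=\sum_{\substack{\fp\in\cP,\ \fq\in\cQ\\ \fp\fq\mid m\ff}}c(m\ff\fp^{-1}\fq^{-1})\quad(m\ne0),\qquad\rho(0)=0 .
\]
Always $0\le\rho(m)\le1$. For $m\neq0$, we have $\rho(m)=1$ if $m\ff$ has a prime factor in each of $\cP$ and $\cQ$ and is not divisible by the square of any prime in $\cP\cup\cQ$. The upper bound sieve therefore gives
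\[
\sum_{|m|\le CN}(1-\rho(m))\ll N^d\Bigl(\prod_{\fp\in\cP}\Bigl(1-\frac1{\Nm\fp}\Bigr)+\prod_{\fq\in\cQ}\Bigl(1-\frac1{\Nm\fq}\Bigr)+L^{-100}\Bigr)\ll N^dE.
\]
So it suffices to prove, for $0<\eta\le1$, that
\begin{equation}\label{amplified}
\sum_m\rho(m)\Bigl(F_m(x_m)-\int F_m\Bigr)\ll N^d(\eta I+E/\eta).
\end{equation}
The theorem then follows by taking $\eta=\sqrt{E/I}$ if $I>E$, and $\eta=1$ otherwise.

Fix blocks $\cP_0\subseteq\cP$ and $\cQ_0\subseteq\cQ$, with norms in $(P^d,2P^d]$ and $(Q^d,2Q^d]$. By the prime ideal theorem for ideal classes, $\#\cP_0\asymp P^d/\log P$ and $\#\cQ_0\ge L$. Choose representatives $\fb,\fb'$ of their classes from a fixed finite set. For $\fp\in\cP_0$ and $\fq\in\cQ_0$, write
\[
\fp=p\fb,\qquad\fq=q\fb',\qquad\text{with }|p_v|\asymp P\text{ and }|q_v|\asymp Q\text{ for all }v.
\]
Put $\fa=\ff(\fb\fb')^{-1}$. Then $\fp\fq\mid m\ff$ means that $m=\mu pq$ with $\mu\in\fa^{-1}$, and in that case $m\ff\fp^{-1}\fq^{-1}=\mu\fa$.

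The left side of \eqref{amplified} thus becomes a sum over pairs of blocks and triples $(\mu,\fp,\fq)$, with $0<|\mu|\ll N/(PQ)$ and with weight $c(\mu\fa)$. Over all blocks there are $O(N^d(\log L)^2)$ triples. Their total weight is $O(N^d)$, because $\rho\le1$.

Let $D=\diag((PQN)^{-1},N)$. For an integral ideal $\fs$ prime to $\fc$, define the marked lattices
\[
z_\mu[\fs]=Dn(\alpha\mu)(\fa\fs\oplus\fo,\,e_2),\qquad z_\mu=z_\mu[\fo].
\]
Since $\fa\fp\fq=pq\ff$, we have the identity
\begin{equation}\label{identity}
x_{\mu pq}=h_{\fp,\fq}\,z_\mu[\fp\fq],\qquad h_{\fp,\fq}=\diag\bigl(PQ/(pq),1\bigr).
\end{equation}
The matrices $h_{\fp,\fq}$ lie in a fixed compact subset of $\mathrm{GL}_2(K_\infty)$. Note that $z_\mu$ depends on the blocks but not on $\fp$ and $\fq$.

\paragraph{Removing the cusp.} Put $t=(PQ)^{-1/2}P^{-1/20}$, so that $t\ge N^{-\sigma/2}$. If $\ell_1(z_\mu)\le t$, then $\mu n\in\cA(O(t))$ for some $0\ne n\in\fa$. A given $r$ arises in this way from $O(L^d\tau(r))$ elements $\mu$. By Lemma \ref{shiulemma}, the number of such $\mu$ is
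\[
\ll L^{O(1)}(t^2N)^d=L^{O(1)}P^{-d/10}\bigl(N/(PQ)\bigr)^d .
\]
This is a proportion $O(1/L)$ of all $\mu$, and we discard them. From now on,
\begin{equation}\label{nothigh}
\ell_1(z_\mu)>(PQ)^{-1/2}P^{-1/20}.
\end{equation}

\paragraph{Cells.} Partition the remaining $\mu$ into $L^{O(1)}$ cells of diameter at most $NL^{-20}/(PQ)$, on each of which both $c(\mu\fa)$ and $\mu\bmod\fc\fa^{-1}$ are constant. Discard the cells with fewer than $N^{1/2}$ elements. Since $PQ\le N^{1/4+o(1)}$, this again removes a proportion $O(1/L)$. Altogether the discarded triples contribute $O(N^dE)$ to \eqref{amplified}.

Fix a cell $\cC$ and an element $\mu_0\in\cC$, and put $F_{\fp,\fq}=F_{\mu_0pq}$. By \eqref{lip2}, we have $F_{\mu pq}=F_{\fp,\fq}+O(L^{-10})$ for all $\mu\in\cC$. Finally, put $k_0=\lfloor L^{1/3-\varepsilon/2}\rfloor$ and split $\cQ_0$ into sets $\cB$ with $k_0\le\#\cB\le2k_0$. Then \eqref{amplified} follows by summing the next proposition over all blocks, cells and sets $\cB$.

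\begin{prop}\label{keyprop}
With averages taken over $\mu\in\cC$, $\fp\in\cP_0$ and $\fq\in\cB$, we have
\[
\avg_{\mu,\fp,\fq}\Bigl(F_{\fp,\fq}(x_{\mu pq})-\int F_{\fp,\fq}\Bigr)\ll\eta\avg_{\fp,\fq}\int F_{\fp,\fq}+\frac E\eta .
\]
\end{prop}

The proof occupies the rest of this section. Put
\[
y_\mu=\bigl(z_\mu,(z_\mu[\fq])_{\fq\in\cB}\bigr),\qquad y_{\mu,\fp}=y_\mu(z_\mu[\fp])=\bigl(z_\mu[\fp],(z_\mu[\fp\fq])_{\fq\in\cB}\bigr).
\]
All $y_\mu$ lie in one $G$-orbit $Y$, and $y_{\mu,\fp}\in Y_\fp$ in the notation of Section \ref{sec:hecke}. Let $U=\{u\in G:|u-1|<L^{-20}\}$. The choice of $k_0$ and of the prime ranges gives
\begin{equation}\label{volumes}
\frac{\vol Y}{\vol U}\ll L^{O(1)}\prod_{\fq\in\cB}(\Nm\fq+1)\le\exp\bigl(O(L^{2/3-\varepsilon/2})\bigr)=P^{o(1)} .
\end{equation}

\subsection{The small primes: concentration}

For $y=(\Lambda,(\Lambda_\fq))\in Y_\fp$, define
\[
S_\fp(y)=\sum_{\fq\in\cB}F_{\fp,\fq}(h_{\fp,\fq}\Lambda_\fq),\qquad I_\fp=\sum_{\fq\in\cB}\int F_{\fp,\fq}.
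\]
Here $h_{\fp,\fq}$ normalizes $G$. By \eqref{identity}, it carries the orbit of $\Lambda_\fq$ onto $X$ and preserves the invariant probability measures.

\begin{lemm}\label{concentration}
The set
\[
\cE_\fp=\{y\in Y_\fp:\ |S_\fp(y)-I_\fp|>\eta I_\fp+200\eta^{-1}\log L\}
\]
has measure $O(L^{-40})$.
\end{lemm}
\begin{proof}
Conditionally on $\Lambda$, the summands of $S_\fp$ are independent and lie in $[0,1]$. Let $B(\Lambda)$ be the conditional mean of $S_\fp$. It also bounds the conditional variance. Bernstein's inequality shows that $|S_\fp-B|>s$ has conditional probability at most $2\exp(-s^2/(2B+s))$. For $s=\eta B+100\eta^{-1}\log L$, this is at most $2L^{-50}$.

Lemma \ref{heckelemma}, applied to each $\fq$ with no auxiliary primes, gives $\|B-I_\fp\|_2\ll k_0L^{-25}$. So $|B-I_\fp|\le1$ outside a set of measure $O(L^{-40})$. These two estimates prove the lemma.
\end{proof}

\subsection{The large prime: separation of neighbours}

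\begin{lemm}\label{separation}
Let $(\mu,u)$ and $(\mu',u')$ be distinct elements of $\cC\times U$ with $uz_\mu=u'z_{\mu'}$. Then $uz_\mu[\fp]=u'z_{\mu'}[\fp]$ holds for at most $O(L/\log P)$ primes $\fp\in\cP_0$.
\end{lemm}
\begin{proof}
Put $g=(u')^{-1}u=1+O(L^{-20})$ and $R=PQN^2$. The matrix
\[
\gamma=\begin{pmatrix}a&b\\c&e\end{pmatrix}=n(-\alpha\mu')D^{-1}gDn(\alpha\mu)
=n(-\alpha\mu')\begin{pmatrix}g_{11}&Rg_{12}\\g_{21}/R&g_{22}\end{pmatrix}n(\alpha\mu)
\]
preserves $\fa\oplus\fo$. Hence $a,e\in\fo$, $b\in\fa$ and $c\in\fa^{-1}$. Also $b=Rg_{12}$, so $|b|\le N^3$. If the two $\fp$-neighbours agree, then $\gamma$ preserves $\fa\fp\oplus\fo$, and so $b\in\fa\fp$. The lemma follows once we show that $b\ne0$.

Suppose that $b=0$. Then $a=g_{11}$ and $e=g_{22}$ are integers at distance less than $1$ from $1$, so both equal $1$. Consequently
\[
c=\alpha(\mu-\mu')+g_{21}/R .
\]
Fix a positive integer $j$ with $j\fa^{-1}\subseteq\fo$. Then $r=j(\mu-\mu')\in\fo$ satisfies $|r|\ll N$ and $\|\alpha r\|\ll N^{-2}$. Since $\kappa<3$, condition \eqref{dioph} forces $r=0$. Thus $\mu=\mu'$, and $c=g_{21}/R$ is too small to be a nonzero element of $\fa^{-1}$. It follows that $g=1$, contrary to the assumption.
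\end{proof}

\subsection{Proof of Proposition \ref{keyprop}}

Choose $\mu\in\cC$, $u\in U$ and $\fp\in\cP_0$ independently and uniformly. We claim that
\begin{equation}\label{transfer}
\mathbf P(uy_{\mu,\fp}\in\cE_\fp)\ll L^{-10}.
\end{equation}
This suffices. Indeed, \eqref{identity} and \eqref{lip1} give
\[
\frac{S_\fp(uy_{\mu,\fp})}{\#\cB}=\avg_{\fq}F_{\fp,\fq}(x_{\mu pq})+O(L^{-10}).
\]
Off $\cE_\fp$, the left side differs from $I_\fp/\#\cB$ by at most $\eta I_\fp/\#\cB+O(\log L/(\eta k_0))$, and $\log L/k_0\ll E$. On $\cE_\fp$ it differs by at most $1$.

For $y\in Y$, let $\cD(y)=\{(\mu,u)\in\cC\times U:uy_\mu=y\}$. By unfolding, the random point $y=uy_\mu$ has density
\[
\delta(y)=\frac{\#\cD(y)}{M_0},\qquad M_0=\#\cC\,\frac{\vol U}{\vol Y}\ge N^{1/2-o(1)} .
\]
Conditionally on $y$, the pair $(\mu,u)$ is uniform in $\cD(y)$.

\paragraph{The size of the density.} For given $\mu$ and $y$, the number of $u$ with $(\mu,u)\in\cD(y)$ is at most the number of elements of $U^{-1}U$ that fix $z_\mu$. The lattice $(PQ)^{1/2}z_\mu$ has covolume $\asymp1$. By \eqref{nothigh} and \eqref{minkowski}, it contains two $K$-independent vectors of size $O(P^{1/20})$, and it has $O(P^{d/10})$ vectors of that size. An automorphism is determined by the images of the two vectors, so there are $O(P^{d/5})$ automorphisms in $U^{-1}U$. With \eqref{volumes} we get
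\[
\|\delta\|_2^2\le\|\delta\|_\infty\le P^{d/5+o(1)}.
\]
Lemmas \ref{heckelemma} and \ref{concentration} now give, for every $\fp\in\cP_0$,
\begin{equation}\label{uniformbranch}
\langle\delta,T_\fp1_{\cE_\fp}\rangle\ll L^{-40}+P^{-d/4}\|\delta\|_2\ll L^{-40}.
\end{equation}

\paragraph{Collisions.} Given $y$ and $\fp$, let $\nu_{y,\fp}$ be the conditional law of the neighbour $uz_\mu[\fp]$, and put
\[
Z(y,\fp)=(\Nm\fp+1)\sum_{\Lambda'}\nu_{y,\fp}(\Lambda')^2 .
\]
The sum is the probability that two independent uniform elements of $\cD(y)$ select the same neighbour. Separate the case where the two elements are equal, and apply Lemma \ref{separation} otherwise. As $\#\cP_0\asymp P^d/\log P$, we obtain
\[
\avg_{\fp}Z(y,\fp)\ll\frac{P^d}{\#\cD(y)}+L .
\]
Since $P^d\le N^{1/4}$, the expectation of $Z$ is $O(P^d/M_0+L)=O(L)$.

\paragraph{Conclusion.} We have $uy_{\mu,\fp}=y(uz_\mu[\fp])$. By Cauchy--Schwarz, the conditional probability of the event in \eqref{transfer} is
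\[
\sum_{\Lambda'}\nu_{y,\fp}(\Lambda')1_{\cE_\fp}(y(\Lambda'))\le Z(y,\fp)^{1/2}\bigl(T_\fp1_{\cE_\fp}(y)\bigr)^{1/2}.
\]
Take the expectation over $y$ and $\fp$, and apply Cauchy--Schwarz again. By \eqref{uniformbranch}, the result is $O(L^{1/2}L^{-20})$. This proves \eqref{transfer}, and with it Proposition \ref{keyprop} and Theorem \ref{equitheorem}.\qed

\section{Pair correlation and sums of Hecke eigenvalues}

\subsection{Proof of Theorem \ref{pairtheorem}}

By linearity we may assume $w,f\ge0$. Take $\ff=\fo$ and $\fc=2\fo$. The substitution $m=n_1-n_2$, $n=n_1+n_2$ is a bijection onto the pairs with $m\equiv n\pmod 2$, and $n_1\ne\pm n_2$ becomes $mn\ne0$. For $(\Lambda,v)\in X$, put
\[
\Theta_m(\Lambda,v)=\sum_{\substack{0\ne x=(y,z)\in\Lambda\\ \det(x,v)\equiv m\ (2)}}w\Bigl(\frac{y+m/N}2,\frac{y-m/N}2\Bigr)f(z).
\]
This vanishes for $|m|>CN$ with a suitable $C$. The marking of $x_m$ is $(0,N)$, so the vector $(n/N,N(\alpha mn+k))$ has determinant $n$ against it. The nonzero vectors with $n=0$ lie outside the support. The left side of \eqref{pairformula} is therefore
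\[
N^{-d}\sum_{m\ne0}\Theta_m(x_m).
\]
By \eqref{siegel} and a Riemann sum,
\[
N^{-d}\sum_m\int\Theta_m=2^{-d}\iint w\Bigl(\frac{y+x}2,\frac{y-x}2\Bigr)dx\,dy\int f+O(1/N)=\int w\int f+O(1/N).
\]

We decompose $\Theta_m$ according to the height. For $j\ge0$, put $\chi_j=\max(0,1-|\log_2\hgt-j|)$. These functions sum to $1$, and $\chi_j(ux)-\chi_j(x)\ll|u-1|$. The function $\Theta_m(x)$ is $O(\hgt(x))$. So are its local Lipschitz constant in $u$, and its Lipschitz constant in $m/N$ on a residue class modulo $2$.

Hence a small constant multiple of $F_m=2^{-j}\chi_j\Theta_m$ satisfies the hypotheses of Theorem \ref{equitheorem}, uniformly in $j$. By the remark after \eqref{siegel}, here $I\ll4^{-j}$. We get
\[
N^{-d}\sum_m\Bigl((\chi_j\Theta_m)(x_m)-\int\chi_j\Theta_m\Bigr)\ll\sqrt E+2^jE .
\]
Omitting the value at $x_0$ changes the left side by $O(2^jN^{-d})$, which is absorbed.

Let $H\ge2$ be a power of $2$, and sum this estimate over $2^j\le H$. The remaining $\chi_j$ are supported on $\hgt>H$. Their contribution to the integrals is $O(1/H)$, and Proposition \ref{cuspprop} bounds their contribution at the points $x_m$ with $m\ne0$. The error in \eqref{pairformula} is thus
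\[
\ll\sqrt E\log H+HL^{-1/3+\varepsilon}+H^{-1}L^{4/\pi-1+\varepsilon}+N^{-\sigma/4}.
\]
With $H\asymp L^{2/\pi-1/3}$, this is $O(L^{2/\pi-2/3+\varepsilon})$. Since $2/3-2/\pi=0.0300\ldots>1/34$, the theorem follows.\qed

\subsection{Proof of Theorem \ref{hecketheorem}}

Let $X$ and $\Phi$ be as in Lemma \ref{kirillovlemma}, and put $\hat f(y)=\int f(x)\psi(-xy)\,dx$. Poisson summation gives
\[
\sum_{k\in\fo}f(N(\alpha r+k))=N^{-d}\sum_{m\in\fd^{-1}}\hat f(m/N)\psi(\alpha mr).
\]
Up to a factor of modulus one, the sum in the theorem is therefore
\[
\sum_{m\in\fd^{-1}}\hat f(m/N)\,\Phi\bigl(a(N)n(\alpha m)\Gamma\bigr).
\]
Put $M=NL^\varepsilon$. Let $\chi$ be a compactly supported Lipschitz function on $K_\infty$ that equals $1$ on the unit ball. As $\Phi$ is bounded and $\hat f$ decays rapidly, inserting $\chi(m/M)$ changes the sum by $O(N^d/L)$. The sum then becomes
\[
\sum_mF_m\bigl(a(M)n(\alpha m)\Gamma\bigr),\qquad F_m(x)=\chi(m/M)\hat f(m/N)\Phi\bigl(a(N/M)x\bigr).
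\]
The functions $F_m$ are bounded and have mean zero. Their Lipschitz constants in $u$ and in $m/M$ are $O(L^{2\varepsilon})$.

Apply Theorem \ref{equitheorem}, with $M$ in place of $N$, to constant multiples of the positive and negative parts of $\Re F_m$ and $\Im F_m$. The main terms cancel. What remains is $O(M^d\sqrt E)=O(N^dL^{-1/6+(d+1)\varepsilon})$, and renaming $\varepsilon$ completes the proof.\qed

\subsection{The Diophantine condition}\label{sec:dioph}

\paragraph{Algebraic points.} Suppose that each $\alpha_v$ is algebraic and lies outside the image of $K$ in $K_v$. Schmidt's subspace theorem over $K$ \cite{Schmidt} says that the pairs $(r,k)\in\fo^2$ with
\[
\prod_v\bigl(|r_v|\,|\alpha_vr_v+k_v|\bigr)^{[K_v:\RR]}<\max(|r|,|k|)^{-\varepsilon}
\]
lie on finitely many $K$-lines. On a line $k=\beta r$ we have $|\alpha r+k|\gg|r|$, because no component of $\alpha+\beta$ vanishes. Off these lines, taking $k$ with $|\alpha r+k|=\|\alpha r\|$, we get $(|r|\,\|\alpha r\|)^d\gg|r|^{-\varepsilon}$. So \eqref{dioph} holds for every $\kappa>2$.

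\paragraph{Sharpness.} The obstruction found in \cite{RS}, in the form given in \cite[Section 1.1]{Hille}, works over every $K$. Let $A$ be a large integer. Let $\alpha\in\RR\subseteq K_\infty$ have partial quotients $a_{j+1}=Aq_j$, where the $q_j$ are the denominators of its convergents. Then $\|\alpha n\|_{\RR/\ZZ}\gg_An^{-2}$ for positive integers $n$. Expanding $r$ in an integral basis, we see that \eqref{dioph} holds with $\kappa=3$.

Take $q=q_j$ and $N=2q$. Since $\|\alpha q\|_{\RR/\ZZ}\le1/(Aq^2)$, every $n\in\fo$ with $|n|\le q$ satisfies
\[
\|\alpha((n+q)^2-n^2)\|\le 6/(AN).
\]
Choose $w\ge0$ equal to $1$ on the unit ball. Choose $0\le f\le1$ equal to $1$ for $|x|\le6/A$ and supported in $|x|\le12/A$. For large $j$, the left side of \eqref{pairformula} is bounded below by a positive constant independent of $A$, whereas $\int w\int f\ll A^{-d}$. Hence Theorem \ref{pairtheorem} does not extend to $\kappa=3$.

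\end{document}
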